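\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[lemma]{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Mm}{\mathcal M}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\step}[1]{\par\smallskip\emph{#1}}

\title[An incidence approach]{The prime geodesic theorem for arbitrary hyperbolic surfaces: an incidence approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the prime geodesic theorem with error $O(X^{3/4-\delta_0})$ for every cofinite Fuchsian group, where $\delta_0>0$ is an absolute constant. The exponent $3/4$ of Selberg and Huber had been lowered only for congruence groups. Our proof uses no arithmetic. Cutting closed geodesics into two arcs leads to an incidence problem between points and curved surfaces in $\R^3$, at the limit of the $L^2$ method. We pass this limit by studying the curves in which neighbouring surfaces meet. The main external input is the Kakeya estimate of Wang and Zahl.
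\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem}
Let $\Gamma$ be a cofinite discrete subgroup of $G=\mathrm{PSL}_2(\R)$. A hyperbolic conjugacy class $P$ of $\Gamma$ has a norm $NP>1$ and a trace $\tr P=NP^{1/2}+NP^{-1/2}$. It corresponds to a closed geodesic of length $\log NP$. Let $\Lambda(P)$ be the length of the underlying primitive geodesic, and put
\[
\Psi(X)=\sum_{NP\le X}\Lambda(P),\qquad \Mm(X)=\sum_{1/2<s_j\le1}\frac{X^{s_j}}{s_j},
\]
where $s_j(1-s_j)$ runs over the eigenvalues of the Laplacian below $1/4$. The trace formula gives $\Psi(X)=\Mm(X)+O(X^{3/4})$. Indeed, smoothing at the relative scale $1/T$ costs $X/T$, and the eigenvalues up to $T^2$ then contribute at most $X^{1/2}T$. The two bounds meet at $T=X^{1/4}$. We ask whether the exponent $3/4$ can be lowered for every $\Gamma$.

\subsection{Previous work and related problems}
\emph{General groups.} The exponent $3/4$ goes back to Selberg and Huber \cite{Hu}; see Randol \cite{Ra} and \cite[Thm.~10.5]{Iw}. Cherubini and Guerreiro \cite{CG} improved it in mean square. We know of no pointwise improvement for any group outside the congruence setting.

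\emph{Congruence groups.} For $\mathrm{PSL}_2(\mathbb Z)$ the exponent was lowered by Iwaniec \cite{Iw84}, by Luo and Sarnak \cite{LS}, and to $25/36+\varepsilon$ by Soundararajan and Young \cite{SY}. Recent improvements are due to Acosta Reche \cite{Ac}, who treats all congruence groups in quaternion algebras over $\mathbb Q$, and to Kaneko \cite{Ka}. The Lindel\"of hypothesis for quadratic characters gives $2/3+\varepsilon$. These proofs depend on Kloosterman sums and $L$-functions, and for the groups they cover they are stronger than ours.

\emph{Incidences.} Our problem resembles the unit distance problem in $\R^3$. There Zahl \cite{Za} broke the bound $n^{3/2}$, using the fact that different pairs of unit spheres meet in different circles. We need an analogue for thickened surfaces and oscillating weights.

\subsection{Main results}
\begin{theorem}[Prime geodesic theorem]\label{thm:pgt}
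There is an absolute constant $\delta_0>0$ such that, for every cofinite Fuchsian group $\Gamma$,
\[
\Psi(X)=\Mm(X)+O_\Gamma(X^{3/4-\delta_0}).
\]
\end{theorem}

This covers all closed hyperbolic surfaces, all non-congruence subgroups of the modular group and all Hecke triangle groups. The constant $\delta_0$ is very small, and we do not compute it. Taking differences gives the following.

\begin{corollary}[Short intervals]
We have $\Psi(X+Y)-\Psi(X)\sim Y$ for $X^{3/4-\delta_0/2}\le Y\le X$. The number of closed geodesics of length exactly $l$ is $O_\Gamma(e^{(3/4-\delta_0)l})$.
\end{corollary}

Theorem~\ref{thm:pgt} follows from a statement in which no group appears. Let $\U=[0,1]^2\times[\frac12,2]$. For $p=(x,y,r)$ and $\xi=(\tilde x,\tilde y,\tilde r)$ in $\U$ put
\[
\langle p,\xi\rangle=r\tilde r(1+y\tilde x)(1+x\tilde y),\qquad u_p(\xi)=\langle p,\xi\rangle-1 .
\]
Let $\psi$ have a smooth Fourier transform supported in $1\le|s|\le4$. For finite sets $E,F\subset\U$ and coefficients $|a_p|,|b_\xi|\le1$ put
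\[
B_T(E,F)=\sum_{p\in E}\sum_{\xi\in F}a_pb_\xi\,\psi\big(Tu_p(\xi)\big).
\]

\begin{theorem}[Incidence estimate]\label{thm:inc}
There is an absolute constant $\kappa_0>0$ with the following property. Let $\kappa>0$ and $T^{\kappa}\le\lambda\le T^{\kappa_0}$. Suppose that $E$ is $(\lambda T)^{-1/3}$-separated, that $F$ is $\lambda^{1/4}T^{-1}$-separated, and that $|F|\le\lambda^{-99/100}T^3$. Then
\[
B_T(E,F)\ll_{\kappa,\psi}\lambda^{-1/100}T^3 .
\]
\end{theorem}

For $|F|=T^3/\lambda$, the trivial bound and the $L^2$ bound both give $T^3$.

\subsection{The strategy in outline}
\step{Step 1: two arcs.} We write a hyperbolic element as a product of two matrices, of norms about $X^{1/8}$ and $X^{3/8}$. Both are close to matrices of rank one, and the normalised trace of the product is close to $\langle p,\xi\rangle$.

\step{Step 2: curves.} If $B_T$ is large, then $\sum_pa_p\psi(Tu_p)$ has much of its $L^2$ mass near the sparse set $F$. Locally, the square of this function is a sum of tubes, one for each pair of neighbouring points of $E$. It cannot concentrate if these tubes overlap no more than expected. This last property is Theorem~\ref{thm:cover}.

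\step{Step 3: planks.} By the Kakeya estimate, excessive overlap forces many tubes to lie in thin planks. We show that such planks can be prolonged step by step, until the curvature of the tubes becomes visible. At that length they cannot exist.

\subsection{What is new}
Bourgain and Kontorovich \cite{BK} treated the trace as a bilinear form in another context. Lemma~\ref{lem:L2} is the usual $L^2$ estimate, as in \cite{Fa}. The passage from pairs of points to curves is modelled on \cite{Za}. Lemma~\ref{lem:lines} is a variant of the high--low argument of Guth, Solomon and Wang \cite{GSW}, and reguli are a standard tool in the Kakeya problem \cite{KZ}. The new parts are the square function argument of Section~\ref{sec:curves}, the exclusion of planks in Section~\ref{sec:planks}, and the use of these tools for closed geodesics.

\subsection{Plan of the paper}
Section~\ref{sec:prelim} contains the quoted results, which we call Facts. Section~\ref{sec:red} derives Theorem~\ref{thm:pgt} from Theorem~\ref{thm:inc}, and Section~\ref{sec:curves} derives Theorem~\ref{thm:inc} from Theorem~\ref{thm:cover}. The latter is proved in Sections~\ref{sec:reg}--\ref{sec:cover}.

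\section{Preliminaries}\label{sec:prelim}
The parameters $X$, $T$ and $m$ are large. Implied constants may depend on $\Gamma$, on $\kappa$, and on finitely many Schwartz seminorms of the test functions. We often use that an $m^{-1/3}$-separated set has $O(m\operatorname{vol}\mathcal K)$ points in any convex set $\mathcal K\subset\R^3$ containing a ball of radius $m^{-1/3}$.

\subsection{Closed geodesics}
Fix a smooth non-increasing function $V$ with $V(v)=0$ for $v\ge1$ and $V(v)+V(-v)=1$.

\begin{fact}[Smoothed count]\label{F:smooth}
For $N^{1/3}\le T\le N$,
\[
\sum_P\Lambda(P)V\big(T(\tr P/N-1)\big)=\Mm(N^2)+O(NT\log N).
\]
In particular $\Psi(X)\ll X$.

\emph{Derivation.} Apply the trace formula \cite[Thm.~10.2]{Iw} to the function
\[
2\sinh(|u|/2)\,V\big(T(2\cosh(u/2)/N-1)\big),
\]
cut off smoothly near $u=0$, below the shortest length. Its Fourier transform is $\ll N(1+|t|)^{-1}(1+|t|/T)^{-5}$ on the real line. A small eigenvalue contributes $N^{2s_j}/s_j+O(N^2T^{-2}+N\log N)$. By the Weyl law, all other terms are $O(NT)$.
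\end{fact}

\begin{fact}[Unfolding and Weyl's integration formula]\label{F:weyl}
Let $f\in C_c^\infty(G)$ be supported on hyperbolic elements. Let $D_f$ be the density of the image of $f\,dg$ under $|\tr|$. With a constant $c>0$ depending only on the Haar measure,
\[
\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma}f(g^{-1}\gamma g)\,dg=c\sum_P\Lambda(P)\frac{D_f(\tr P)}{\sqrt{(\tr P)^2-4}}.
\]
\end{fact}

\subsection{Tubes and lines}
\begin{fact}[Wang--Zahl; {\cite[Cor.~1.10]{WZ}}]\label{F:WZ}
For every $\nu>0$ there is $k$ such that the following holds for small $\delta$. Let $\mathbb T$ be a set of essentially distinct $\delta$-tubes in the unit ball of $\R^3$, each of volume $v$. Suppose that every convex set $\mathcal K$ contains at most $\Delta\operatorname{vol}(\mathcal K)/v$ of them. Choose a measurable subset of each tube, with volumes adding up to at least $\theta v|\mathbb T|$. Then the union of these subsets has volume at least $\delta^\nu\theta^k\Delta^{-1}v|\mathbb T|$.
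\end{fact}

\begin{lemma}[Crossings of separated lines]\label{lem:lines}
Let $\mathcal L\subset\R^2\times\R^2$ be finite and $1$-separated, and let $s\ge1$, $\nu>0$. Consider the ordered pairs of elements of $\mathcal L$ whose difference $(z_0,z_1)$ satisfies $|z_0+tz_1|\ll1/s$ and $|z_1|\ll s$. On average over $t\in[0,1]$, their number is $\ll_\nu s^\nu|\mathcal L|$.
\end{lemma}

\begin{proof}
Summing over all ordered pairs, put
\[
\mathcal N(a,b)=\sum\int_\R e^{-\pi(t^2+|z_0+tz_1|^2/a^2+|z_1|^2/b^2)}dt=a^2\int_{\R^2}e^{-\pi a^2|\zeta|^2}\mathcal S(\zeta,b)\,d\zeta,
\]
where $\mathcal S(\zeta,b)=\sum e^{2\pi i\zeta\cdot z_0}e^{-\pi Q(z_1)}$ and $Q(v)=(\zeta\cdot v)^2+|v|^2/b^2$. Let $a=1/s$, $b=s$ and $2\le B\le s$.

\step{Narrowing the angle.} Fourier inversion in $z_1$ shows that $\mathcal S\ge0$ and that $(\det Q)^{1/2}\mathcal S$ increases with $Q$. Since $\det Q=b^{-2}(|\zeta|^2+b^{-2})$, we get $\mathcal S(\zeta,b)\le2B\,\mathcal S(\zeta,b/B)$ for $|\zeta|\ge1$. The range $|\zeta|\le1$ contributes $\ll a^2\mathcal N(1,b)\ll|\mathcal L|$, by separation. Hence $\mathcal N(a,b)\ll|\mathcal L|+B\mathcal N(a,b/B)$.

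\step{Thickening.} The integral over $t$ equals $a(a^2+|z_1|^2)^{-1/2}$ times an increasing function of $a$. For $|z_1|\ge1$ it therefore grows by a factor $\gg B$ when $a$ is replaced by $Ba$. The pairs with $|z_1|\le1$ contribute $O(|\mathcal L|)$. Thus
\[
\mathcal N(1/s,s)\ll B|\mathcal L|+\mathcal N(B/s,s/B)
\]
with an absolute constant. Iterate, with $B$ large in terms of $\nu$.
\end{proof}

\section{From closed geodesics to incidences}\label{sec:red}
In this section we assume Theorem~\ref{thm:inc} and prove Theorem~\ref{thm:pgt}. Let $P_s(E)$ be the number of ordered pairs in $E$ at distance at most $s$, the diagonal included.

\subsection{The $L^2$ bound}
\begin{lemma}\label{lem:L2}
For $T\ge1$ and any finite $E,F\subset\U$, we have $B_T(E,F)\ll T\,P_{1/T}(E)^{1/2}P_{1/T}(F)^{1/2}$.
\end{lemma}

\begin{proof}
Let $Y=\sum_pa_p\psi(Tu_p)$, multiplied by a smooth cut-off equal to $1$ on $\U$. Cauchy's inequality and Sobolev's inequality on cubes of side $1/T$ give
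\[
|B_T|^2\ll P_{1/T}(F)\,T^3\sum_{|\alpha|\le2}T^{-2|\alpha|}\|\partial^\alpha Y\|_2^2 .
\]
Each $T^{-|\alpha|}\partial^\alpha Y$ is a combination of sums of the same type as $Y$, with smooth amplitudes. So it suffices to show that the terms $p$ and $p'$ have inner product $\ll T^{-1}(1+T|p-p'|)^{-4}$.

By Fourier inversion we meet the phase $T(su_p-s'u_{p'})$ with $|s|,|s'|\asymp1$. Its gradient has size $T|(x-x',y-y',sr-s'r')|$, which also bounds its higher derivatives. Integrating by parts, and then over $s$ and $s'$, gives $O(T^{-1}(1+T|x-x'|+T|y-y'|)^{-4})$. If $|r-r'|$ is much larger than $|x-x'|+|y-y'|$, then $|u_p-u_{p'}|\gg|r-r'|$, and the claim follows from the decay of $\psi$.
\end{proof}

\subsection{Two arcs}
Let $X=N^2$, $\kappa=\kappa_0/5$, $m=X^{1/4+\kappa}$ and $m'=X/m$. Put
\[
\mathbf g_m(p)=\begin{pmatrix}a&ay\\ax&axy+1/a\end{pmatrix},\qquad a=r\sqrt m .
\]
In these coordinates Haar measure is a constant times $mr\,dp$. For $g,h\in\Gamma\backslash G$ let
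\[
E=\{p\in\U:\mathbf g_m(p)\in g^{-1}\Gamma h\},\qquad F=\{\xi\in\U:\mathbf g_{m'}(\xi)\in h^{-1}\Gamma g\}.
\]
Multiplying out gives
\[
\tau(p,\xi):=N^{-1}\tr\big(\mathbf g_m(p)\mathbf g_{m'}(\xi)\big)=\langle p,\xi\rangle+O(1/m),
\]
and the same holds for the derivatives.

Fix a smooth $0\le f\le1$, supported inside $\U$, such that $f(p)f(\xi)>0$ for some solution of $\langle p,\xi\rangle=1$. View $f$ as a function on $G$ through $\mathbf g_m$ and through $\mathbf g_{m'}$, and apply Fact~\ref{F:weyl} to the convolution of these two functions. For any smooth $\Phi$ we obtain
\begin{equation}\label{geom}
\iint\sum_{p\in E,\,\xi\in F}f(p)f(\xi)\Phi(\tau(p,\xi))\,dg\,dh=\sum_P\Lambda(P)\,(\varpi\Phi)(\tr P/N).
\end{equation}
Since $\tau$ is a submersion, the weight $\varpi\ge0$ is Lipschitz uniformly in $X$, and $\varpi(1)\asymp1$.

If $E$ and $F$ are both non-empty, then $g^{-1}\Gamma g$ and $h^{-1}\Gamma h$ contain hyperbolic matrices of size $O(N)$. So we may restrict $g$ and $h$ to the part of $\Gamma\backslash G$ of height at most $X$ in each cusp. All integrals below are over this part.

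\begin{lemma}[Close pairs]\label{lem:pairs}
We have $\iint|E|\ll m$ and, for $1/X\le s\le1$,
\[
\iint\big(P_s(E)-|E|\big)\ll m(ms^3+s\log^2X).
\]
The same holds for $F$, with $m'$ in place of $m$.
\end{lemma}

\begin{proof}
Unfolding the integral over $g$ gives the first claim. For the second it gives
\[
\ll m\int\sum_{1\ne\gamma\in\Gamma}\operatorname{vol}\{p:\mathbf g_m(p)k=\mathbf g_m(p')\text{ with }|p-p'|\le s\}\,dh,\qquad k=\pm h^{-1}\gamma h .
\]
Let $\|k-1\|\asymp\varrho$. The condition forces $\varrho\ll ms$ and, by the first rows, $|(1,y)(k-1)|\ll s$. Hence the volume is $\ll\min(1,s/\varrho)$, and $|\tr k-2|=|\det(k-1)|\ll s\varrho$.

We now unfold by conjugacy classes. The measure of those $h$, modulo the centraliser, for which $\|k-1\|\ll\varrho$ is $\ll\varrho\Lambda(P)/\tr P$ for a hyperbolic class $P$. It is $\ll\varrho$ for each of the finitely many elliptic classes. For the $n$-th power of a primitive parabolic element it is $\ll\varrho/|n|$, and it vanishes unless $n\ll\varrho X$. As $\Psi(X)\ll X$, the total is $\ll\varrho(s\varrho+\log X)$. Sum over dyadic $\varrho$.
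\end{proof}

\subsection{Proof of Theorem~\ref{thm:pgt}}
\begin{proposition}\label{prop:window}
There is an absolute $\eta>0$ such that, for $\psi_0\in C_c^\infty([-2,2])$ with $\int\psi_0=0$ and $X^{1/4-\eta}\le T\le X^{1/4+\eta}$,
\[
\sum_P\Lambda(P)\psi_0\big(T(\tr P/N-1)\big)\ll X^{3/4-\eta}.
\]
\end{proposition}

\begin{proof}
Take $\eta$ small in terms of $\kappa$. By Fact~\ref{F:smooth}, the classes with $|\tr P/N-1|\ll1/T$ have total weight $\ll X^{3/4+2\eta}$. So in \eqref{geom} we may replace $\varpi$ by $\varpi(1)$, and $\tau(p,\xi)$ by $\langle p,\xi\rangle$, with an error $\ll X^{3/4+2\eta}T/m$.

\step{Frequencies.} Write $\psi_0(Tv)=\sum_Uc_U\psi_U(Uv)+O(T^{-2})$. Here $U\ge1$ is dyadic, the $\psi_U$ form a bounded family of functions as in Theorem~\ref{thm:inc}, and $c_U\ll\min((U/T)^2,(T/U)^{10})$. The term $O(T^{-2})$ contributes $\ll XT^{-2}\log^2X$. By Lemmas~\ref{lem:L2} and~\ref{lem:pairs},
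\[
\iint|B_U(E,F)|\ll UX^{1/2}(1+m/U^3)^{1/2}(1+m'/U^3)^{1/2}\log^2X .
\]
This suffices unless $X^{1/4-3\eta}\le U\le X^{1/4+3\eta}$, which we now assume.

\step{Clusters.} Let $D=X^{\kappa/250}$. Let $E_1$ consist of the points of $E$ that have more than $D$ points of $E$ within distance $m^{-1/3}$. Define $F_1$ likewise, with $m'$. Lemma~\ref{lem:pairs} gives
\[
\iint P_{1/U}(E_1)\ll m/D,\qquad\iint P_{1/U}(F_1)\ll m'/D,
\]
because $m'/U^3\le X^{-\kappa+9\eta}$. By Lemma~\ref{lem:L2}, the terms with $p\in E_1$ or $\xi\in F_1$ contribute $\ll UX^{1/2}D^{-1/2}$.

\step{Separated sets.} The rest of $E$ is a union of $O(D)$ sets that are $m^{-1/3}$-separated, and similarly for $F$. Theorem~\ref{thm:inc} applies to them, with $U$ in place of $T$ and $\lambda=m/U=X^{\kappa+O(\eta)}$. They contribute $\ll D^2X^{3/4-\kappa/100+O(\eta)}$. Both contributions are $\ll X^{3/4-\kappa/500+O(\eta)}$.
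\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pgt}]
It suffices to count the classes with $v:=\tr P/N-1\le0$. Let $T_0=X^{1/4-\eta/2}$, and let $T_1\asymp X^{1/4+\eta/2}$ be $T_0$ times a power of $2$. The indicator of $v\le0$ lies between the two functions $V(T_1v_\pm)$, where $v_\pm=v\pm1/T_1$. We have
\[
V(T_1v_\pm)=V(T_0v_\pm)+\sum_{T=2^iT_0<T_1}\big(V(2Tv_\pm)-V(Tv_\pm)\big).
\]
By Fact~\ref{F:smooth}, the first term gives $\Mm(X)+O(X/T_1+X^{1/2}T_0\log X)$. The others have mean zero, so Proposition~\ref{prop:window} applies to them. We may take $\delta_0=\eta/3$.
\end{proof}

\section{From incidences to curves}\label{sec:curves}

\subsection{The curves and the covering theorem}
For $p=(x,y,r)$ put $\hat x=(x,1)$ and $\phi_p(t)=1/(r(1+yt))$. In the coordinates $t=\tilde x$, $w=(\tilde r\tilde y,\tilde r)$ we have
\[
u_p=\frac{w\cdot\hat x}{\phi_p(t)}-1 .
\]
For each $t\in[0,1]$ the map $p\mapsto(x,\phi_p(t),\dot\phi_p(t))$ is bi-Lipschitz, and $\ddot\phi_p=2\dot\phi_p^2/\phi_p$.

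Let $E\subset\U$ be $m^{-1/3}$-separated, and let $\ep$ be a small dyadic number. Let $\Cc$ be the set of pairs $C=(p,p')$ in $E$ with
\[
\ep/2<x'-x\le\ep,\qquad|p-p'|\le200\ep .
\]
Then $|\Cc|\ll L:=m^2\ep^3$. The surfaces $u_p=0$ and $u_{p'}=0$ meet in the graph of the function $w_C:[0,1]\to\R^2$ defined by $w_C\cdot\hat x=\phi_p$ and $w_C\cdot\hat x'=\phi_{p'}$. It has bounded $C^3$ norm. We call $C$ a \emph{curve}, and $p,p'$ its \emph{points}.

For a dyadic interval $J\subset[0,1]$ with length $\ell$ and left endpoint $t_J$, put
\[
\sigma_\ell=\ell^{1/2}L^{-1/4},\qquad j_J(f)=\sigma_\ell^{-1}\big(f(t_J),\ell\dot f(t_J)\big),\qquad\pi_J(C)=j_J(w_C).
\]
Thus $\pi_J(C)$ is a $2\times2$ matrix, and the scale is chosen so that a unit cube of $\R^4$ should contain about one curve. The \emph{cell} of $(C,J)$ consists of $J$ and the unit lattice cube containing $\pi_J(C)$. A set $I$ of pairs $(C,J)$ with $|J|=\ell$ has \emph{density} $\ell|I|/L$.

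\begin{theorem}[Covering theorem]\label{thm:cover}
There is an absolute $\kappa_1>0$ with the following property. Let $\kappa>0$, let $m$ be large in terms of $\kappa$, and let $m^{-\kappa_1}\le\ep\le m^{-\kappa}$ and $m^{-1}\le\ell_0\le m^{-9/10}$. Then every set of pairs $(C,J)$ with $|J|=\ell_0$ and density $\beta\ge\ep^{10}$ occupies at least $\ep^{1/50}\beta^2L/\ell_0$ cells.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:inc}}
Let $K=\lambda^{1/4}$ and $m=K^4T$, so that $|F|\le T^3K^{-3.96}$.

\step{Step 1: a volume bound.} For $p\ne p'$, the set where $|u_p|\le\delta_1$ and $|u_p-u_{p'}|\le\delta_2$ has volume $\ll\delta_1\delta_2/|p-p'|$. Indeed, $\log(\langle p,\xi\rangle/\langle p',\xi\rangle)$ does not depend on $\tilde r$. Its derivatives in $\tilde x$ and $\tilde y$ have sizes $|y-y'|$ and $|x-x'|$, and it has size $|r-r'|$ when these are much smaller.

If $\delta_1\ge K/T$ and $\delta_2\ge|p-p'|K/T$, the number of points of $F$ in this set is $\ll(T/K)^3\delta_1\delta_2/|p-p'|$. Hence $n(\xi)=\sum_p(1+T|u_p(\xi)|/K)^{-10}$ satisfies $\sum_Fn^2\ll T^3K^7$, and so
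\begin{equation}\label{unsigned}
\sum_{\xi\in F}n(\xi)\ll T^3K^{1.52}.
\end{equation}

\step{Step 2: the square function.} Let $\chi$ be a real even Schwartz function with $\chi(0)=1$ and with $\hat\chi$ supported in $[-1,1]$. By \eqref{unsigned}, $B_T=\sum_Fb_\xi Y(\xi)+O(T^3K^{-0.48})$, where
\[
Y=\sum_pa_p\psi(Tu_p)\chi(Tu_p/K)=\int\hat\psi(s)\sum_pa_pe^{2\pi isTu_p}\chi(Tu_p/K)\,ds .
\]
Divide $\U$ into cubes of side $1/K$. For each $\xi$, all but $O(K^2)$ of them contribute a negligible amount. Take a smooth $\omega\ge|\hat\psi|$ supported in $\frac12\le|s|\le5$. By Cauchy's inequality,
\[
|Y|^2\ll K^2\mathcal G+T^{-10},\qquad\mathcal G=\sum a_p\overline{a_{p'}}\,g_{pp'},
\]
where $p,p'$ lie in the same cube and
\[
g_{pp'}=\check\omega\big(T(u_p-u_{p'})\big)\chi(Tu_p/K)\chi(Tu_{p'}/K).
\]
We shall prove
\begin{equation}\label{goal}
\sum_{\xi\in F}|\mathcal G(\xi)|\ll T^3K^{1.8}\log^2T .
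\end{equation}
This gives $|B_T|^2\ll T^6K^{-0.16}\log^2T$, and hence the theorem.

\step{Step 3: reduction to $\Cc$.} The terms $p=p'$ are covered by \eqref{unsigned}. By Step~1, the terms with $0<|p-p'|\le K^{-3}$ contribute $\ll TK^{-2}\sum|p-p'|^{-1}\ll T^3$. If $|r-r'|\ge100\max(|x-x'|,|y-y'|)$, then $|u_p-u_{p'}|\gg m^{-1/3}$, and the term is negligible.

The form $\langle p,\xi\rangle$ is unchanged when we exchange the first two coordinates of both points. So we may assume $|x-x'|\ge|y-y'|$, and by conjugation also $x'>x$. It remains to treat $O(\log T)$ sums over subsets of families $\Cc$ with $K^{-3}\ll\ep\ll K^{-1}$. For one such family put
\[
a=1/(\ep T),\qquad D=aL^{1/2}=K^4\ep^{1/2},
\]
and choose $\ell_0\asymp aD$ dyadic. Then $\sigma_{\ell_0}\asymp a$, and Theorem~\ref{thm:cover} applies if $\kappa_0$ is small.

\step{Step 4: tubes.} For fixed $t$, regard $g_C$ as a function of $z=w-w_C(t)$. It is $\ll(1+|z|/a)^{-10}$. Its frequencies have the form
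\[
\zeta=T\big(s_1\hat x/\phi_p-s_2\hat x'/\phi_{p'}\big),\qquad|s_1|\asymp1,\quad s_1-s_2\ll1/K,
\]
so $1/a\ll|\zeta|\ll T/K$. On an interval $J$ of length $\ell_0$ we freeze this profile at $t_J$ and replace $w_C$ by its tangent line. The total error in \eqref{goal} is $O(T^2K^{O(1)})$, which is acceptable.

Sort the pairs $(C,J)$ according to the dyadic size $M$ of the number of curves in their cell. Let $\beta_M$ be the density of the class $M$. If $\beta_M<\ep^{10}$, the class contributes $\ll(T/K)^3\beta_MLa^2\ll T^3$. Otherwise Theorem~\ref{thm:cover} gives
\begin{equation}\label{tail}
M\beta_M\ll\ep^{-1/50}\ll K^{0.06}.
\end{equation}

\step{Step 5: orthogonality.} Fix $M$ and $J$, and let $n_J$ be the number of curves of class $M$ over $J$. Multiply the sum of their straightened tubes by $\vartheta((t-t_J)/\ell_0)$, where $\vartheta$ is a band-limited Schwartz function with $\vartheta\ge1$ on $[0,1]$. Call the product $\mathcal G_J$.

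Split $\mathcal G_J$ according to the square of side $\asymp1/D$ that contains $\dot w_C(t_J)$. The part belonging to the square with centre $v$ has frequencies $(\zeta_0,\zeta)$ with $\zeta\ne0$ and $|\zeta_0+\zeta\cdot v|\ll|\zeta|/D$. Each frequency belongs to $O(D)$ parts. Within one part, $O(M)$ tubes pass through any ball of radius $a$. Therefore
\[
\|\mathcal G_J\|_2^2\ll DM\ell_0a^2n_J .
\]
All frequencies are $O(T/K)$, and $F$ is $K/T$-separated. So $\sum_F|\mathcal G_J|^2\ll(T/K)^3\|\mathcal G_J\|_2^2$, and the sum of these bounds over $J$ is $\ll(T/K)^3D^3M\beta_M$. By \eqref{tail} and $D^2\ll K^7$, the class $M$ contributes
\[
\ll|F|^{1/2}(T/K)^{3/2}K^{21/4+0.03}\le T^3K^{1.8}.
\]
This proves \eqref{goal}.\qed

\section{Regular curves}\label{sec:reg}
The rest of the paper proves Theorem~\ref{thm:cover}. With a large absolute integer $A$, put
\[
Z=\ep^{-100},\qquad H=Z^A,\qquad R=H^{10},\qquad S=R^4 .
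\]
We take $\kappa_1$ so small that $S\le m^{1/1000}$. The notation $U\la U'$ means $U\le Z^{O(1)}U'$ with an absolute exponent \emph{independent of $A$}, and $U\approx U'$ means $U\la U'\la U$. Note that $\log m\le1/\ep$.

A dyadic length $\ell$ is \emph{admissible} if $\ell\ge m^{-4/5}$ and $H\ell^2\le\sigma_\ell$. In that case $\sigma_\ell\le L^{-1/3}$ and $S\sigma_\ell/\ell\le m^{-1/20}$.

For $C=(p,p')$ and $q\in E$, with first coordinate $x_q$, put
\[
f_q=\phi_q-w_C\cdot\hat x_q,\qquad\Tt_J(C,\rho)=\{q\in E:|j_J(f_q)|\le\rho\}.
\]
The expected size of this set is $\ep^{-3/2}\rho^2$. We call $C$ \emph{regular over $J$} if the following conditions hold.
\begin{itemize}
\item[(R1)] $|y-y'|\ge\ep/Z$.
\item[(R2)] For $Z\le\rho\le S$, each interval of length $\ep$ contains $x_q$ for $O(\ep^{-1/2}\rho^2)$ points $q\in\Tt_J(C,\rho)$. The implied constant is absolute.
\item[(R3)] For $1\le\rho\le S$ and $1/S\le h\le1$, at most $Z^3(1+h\rho^2)$ points $q\in\Tt_J(C,\rho)$ have $x_q$ within $h$ of $x$ or $x'$.
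\item[(R4)] $\Tt_J(C,Z^{-20})=\{p,p'\}$.
\end{itemize}

Curvature enters through the following identities. At a fixed time let
\[
\Theta(x)=w_C\cdot\hat x,\qquad\dot\Theta(x)=\dot w_C\cdot\hat x,\qquad k=2\dot\Theta^2/\Theta .
\]
Then
\begin{equation}\label{curv}
k''=\frac{4\det(w_C,\dot w_C)^2}{\Theta^3},\qquad|\det(w_C,\dot w_C)|\asymp\frac{|y-y'|}{\ep},\qquad\ddot\phi_q=k(x_q)+O(|f_q|+|\dot f_q|),
\end{equation}
where the last formula holds when $f_q$ is small.

\subsection{Most curves are regular}
\begin{lemma}\label{lem:reg}
For admissible $\ell$, the irregular pairs $(C,J)$ with $|J|=\ell$ have density $O(\ep^{50})$.
\end{lemma}

\begin{proof}
Condition (R1) fails for $O(L/Z)$ curves. For $\delta\le\alpha\le1$ put
\[
\mathcal B_t(\delta,\alpha)=\{q\in E:|f_q(t)|\le\delta,\ |\dot f_q(t)|\le\alpha\}.
\]
For $\rho\ge Z^{-20}$ and every $t\in J$, we have $\Tt_J(C,\rho)\subset\mathcal B_t(\delta,\alpha)$ with $\delta\asymp\rho\sigma_\ell$ and $\alpha=\delta/\ell$. So it suffices to bound the density, that is, the measure divided by $L$, of the corresponding sets of pairs $(C,t)$.

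\step{Step 1: two points.} Let $q\ne q'$ and $d=|x_q-x_{q'}|$. Call $t$ \emph{close} if $|\phi_q-\phi_{q'}|\ll d+\delta$ and $|\dot\phi_q-\dot\phi_{q'}|\ll d+\alpha$ at $t$. Close times exist only if $|q-q'|\ll d+\alpha$. Since $1/\phi_q-1/\phi_{q'}$ is linear in $t$, they have measure
\begin{equation}\label{close}
\ll\frac{d+\delta}{|q-q'|}\ll\frac{(d+\delta)(d+\alpha)}{|q-q'|^2}.
\end{equation}

\step{Step 2: a variance.} Let $\bar n=m\delta\alpha\ge Z$, and let $g$ be the indicator of $[-3\delta,3\delta]\times[-3\alpha,3\alpha]$. Divide $[0,1]$ into intervals $\mathcal I$ of length $\ep$. For $b,c\in\R^2$ put
\[
n_{\mathcal I}(t,b,c)=\sum_{x_q\in\mathcal I}g\big((\phi_q,\dot\phi_q)(t)-bx_q-c\big).
\]
Let $n_{\mathcal I}^\flat$ be the average of $n_{\mathcal I}$ over the translates of $c$ by a disc of radius $\varrho=m^{-1/3}$, and let $n_{\mathcal I}^\sharp=n_{\mathcal I}-n_{\mathcal I}^\flat$. By separation, $n_{\mathcal I}^\flat\ll\ep\bar n$ for bounded $b$.

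Integrate $\sum_{\mathcal I}|n_{\mathcal I}^\sharp|^2$ over $t\in[0,1]$, $c\in\R^2$ and $b$, with a smooth compactly supported weight in $b$ that equals $1$ on all relevant slopes. The diagonal gives $O(\bar n)$. A pair $q\ne q'$ gives $O((\delta\alpha)^2|q-q'|^{-2})$, by \eqref{close} for $(\delta,\alpha)$ and for $(\delta+\varrho,\alpha+\varrho)$. If $d>\varrho$, we may move the averaging onto the weight in $b$, and this gains a factor $\varrho/d$. By separation, the integral is $\ll\bar n+\bar n^2m^{-1/4}$.

\step{Step 3: flat times.} Suppose that some $\mathcal I$ contains $x_q$ for more than $A_0\ep\bar n$ points of $\mathcal B_t(\delta,\alpha)$, where $A_0$ is a large constant. Then, on a set of $(b,c)$ of measure $\asymp(\delta\alpha)^2$, both points of $C$ are counted by $\sum n_{\mathcal I}$, and $\max n_{\mathcal I}\le2\max|n_{\mathcal I}^\sharp|$. A given $(t,b,c)$ arises in this way from at most $(\sum n_{\mathcal I})^2\ll\ep^{-2}\sum|n_{\mathcal I}^\sharp|^2$ curves. So these pairs $(C,t)$ have density $\ll\ep^{-5}/Z$.

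We discard them for all dyadic $\delta,\alpha$, and call the remaining pairs \emph{flat}. For a flat pair and any $\delta\le\alpha\le1$, each interval of length $\ep$ contains $x_q$ for $O(\ep(Z+m\delta\alpha))$ points of $\mathcal B_t(\delta,\alpha)$. This gives (R2).

\step{Step 4: points with $x_q$ near $x$ or $x'$.} Let $h\ge\max(\alpha,1/S)$. We count flat $(C,t)$ together with a point $q\ne p$ of $\mathcal B_t(\delta,\alpha)$ for which $d=|x_q-x|\le h$. Here $t$ is close for $p$ and $q$, and $|p-q|\ll h$. Given $p$, $q$ and $t$, the slope of $\Theta$ is determined within $O(\delta/(d+\delta))$, and that of $\dot\Theta$ within $O(\alpha/(d+\alpha))$. By flatness there are
\[
\ll Z+\frac{m\delta\alpha}{(d+\delta)(d+\alpha)}
\]
choices for $p'$. Summing with \eqref{close} and dividing by $L$, we obtain
\begin{equation}\label{first}
\ll\ep^{-3}(Zh^3+hm\delta\alpha).
\end{equation}
The same holds with $p$ and $p'$ exchanged. Markov's inequality now gives (R3).

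\step{Step 5: condition (R4).} Here $\delta\asymp Z^{-20}\sigma_\ell$. By \eqref{first} with $h=1/Z$, we need only treat points $q$ with $x_q$ at distance at least $1/Z$ from $x$ and $x'$. We bound the average number of such points in $\mathcal B_t(\delta,\alpha)$ over the flat times of a fixed curve.

First let $|\dot f_q|\asymp\alpha'$ with $m^{-1/3}\le\alpha'\le\alpha$. Divide time into intervals of length $1/(m\alpha'^2)$. Throughout such an interval, $q$ satisfies $f_q\ll1/(m\alpha')$ and $\dot f_q\ll\alpha'$. So an interval containing a flat time has $O(Z)$ such points. Each is counted for a time $O(\delta/\alpha')$, since $f_q$ is rational of bounded degree. The average is $\ll Zm\delta\alpha'$, and the sum over dyadic $\alpha'$ is $\ll Z^{-38}$.

Now let $|\dot f_q|\le m^{-1/3}$, and use intervals of length $m^{-1/3}$. Again $O(Z)$ points occur. By \eqref{curv}, $\ddot f_q$ equals, up to $O(m^{-1/3})$, the error of linear interpolation of $k$ between $x$ and $x'$, evaluated at $x_q$. Hence $|\ddot f_q|\gg Z^{-4}$ by (R1), and $q$ is counted for a time $O(Z^2\delta^{1/2})$. The average is $\ll Z^3m^{1/3}\delta^{1/2}\ll Z^{-6}$.
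\end{proof}

\subsection{Counting regular curves}
The \emph{difference} of two curves over $J$ is the matrix $z=\pi_J(C)-\pi_J(C')$, with columns $z_0,z_1$. A set of regular curves is an \emph{$(a,b)$-plank} with unit normal $e\in\R^2$ if all its differences satisfy $|e^Tz|\le a$ and $|z|\le b$.

The points of $C'$ lie in $\Tt_J(C,2|z|)$. If the two curves share a point $q$, then $\hat x_q^Tz=0$. In that case
\begin{equation}\label{share}
|z|\ll\frac{|e^Tz|}{|\det(e,\hat x_q)|},\quad\text{and the other point of $C'$ lies in }\Tt_J(C,O(\ep|z|)).
\end{equation}

\begin{lemma}\label{lem:count}
Let $|J|$ be admissible, and let $\rho,a,b\le S^{3/4}$.
\begin{itemize}
\item[(i)] For $\rho\ge Z^2$, a cube of side $\rho$ contains $\pi_J(C)$ for $O(\rho^4)$ regular curves.
\item[(ii)] An $(a,b)$-plank has $\la(1+a^2)(1+b^2)$ curves. If $a\le Z^{-21}$ and $b\ge Z$, it has $O(\ep^{-3/2}b^2)$ curves.
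\item[(iii)] Distinct regular curves have $|z|\ge Z^{-21}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{(i)} By (R2) there are $O(\ep^{-3/2}\rho^2)$ choices for the first point. By \eqref{share} and (R2) there are then $O(\ep^{-1/2}(\ep\rho)^2)$ choices for the second.

\emph{(ii)} Every curve has a point $q$ with $|\det(e,\hat x_q)|\gg\ep$. There are $\ll\ep^{-3/2}(Z+b)^2$ choices for it. By \eqref{share} and (R2), there are then $\la1+a^2$ choices for the other point. If $a\le Z^{-21}$, there is only one, by (R4).

\emph{(iii)} This follows from (R4).
\end{proof}

\section{Planks}\label{sec:planks}
A \emph{system} at length $\ell$ assigns to each dyadic interval $J$ of that length a family of disjoint $(1/R,R)$-planks $W$ over $J$, with normals $e_W$. Put
\[
\Pi(\ell)=\max_{\text{systems}}\ \frac{\ell}{LR^2}\sum_J\sum_W|W|^2 .
\]
Lemma~\ref{lem:count}(ii) gives $\Pi(\ell)\ll\ep^{-3/2}$. Choose a dyadic $\ell_*$ with $\ell_*^2/\sigma_{\ell_*}\asymp H^{-1/2}R^{-1}$. Then $H\ell_*$ is admissible.

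\begin{proposition}[No dense planks]\label{prop:planks}
We have $\Pi(\ell)\ll1$ for all $\ell=\ell_*H^{-i}\ge m^{-4/5}$, $i\ge0$.
\end{proposition}

We shall prove that $\Pi(\ell)\ll1+\Pi(H\ell)$ for $i\ge1$ (Lemma~\ref{lem:grow}) and that $\Pi(\ell_*)\ll1$ (Lemma~\ref{lem:end}). As $i=O_\kappa(1)$, the proposition follows.

Fix a system at length $\ell$. Over each interval $J'$ of length $H\ell$, delete the curves that are not regular over $J'$. By Lemmas~\ref{lem:reg} and~\ref{lem:count}(ii), this changes the quantity defining $\Pi(\ell)$ by $O(1)$. Now fix $J'$, and put
\[
\Sigma=\frac1H\sum_{J\subset J'}\sum_W|W|^2=\sum_{C,C'}\omega(C,C'),
\]
where $\omega(C,C')$ is the proportion of $J\subset J'$ over which $C$ and $C'$ lie in the same plank.

From here on, differences are taken over $J'$ unless stated otherwise. Let $t=(t_J-t_{J'})/(H\ell)$. By Taylor's formula, two curves in a plank $W$ over $J$ satisfy
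\begin{equation}\label{scale}
\begin{aligned}
|z_0+tz_1|&\ll H^{-1/2}R,&|z_1|&\ll H^{1/2}R,\\
|e_W\cdot(z_0+tz_1)|&\ll H^{-1/2}/R+\mathcal E,\qquad&|e_W\cdot z_1|&\ll H^{1/2}/R+\mathcal E,
\end{aligned}
\end{equation}
with $\mathcal E=H^{3/2}\ell^2/\sigma_\ell$. We have $\mathcal E\ll H/R$ always, and $\mathcal E\ll H^{-1/2}/R$ if $i\ge1$. In particular, for $1\le\rho\le H^{-1/2}R$, the set $\pi_{J'}(W)$ meets $O(R^2/\rho^2)$ cubes of a grid of side $\rho$.

\subsection{Aligning the normals}
Angles are taken between lines. We use the following remark twice. Suppose that each curve carries a finite measure $\mu_C$ on directions. Then there are directions $e(C)$ such that
\begin{equation}\label{major}
\sum_C\mu_C\{e:\angle(e,e(C))>\theta\}\ll\Big(L\sum_C(\mu_C\times\mu_C)\{\angle>\theta\}\Big)^{1/2}.
\end{equation}
Indeed, choose $e(C)$ to minimise the term on the left. The square of that term is then at most the corresponding term on the right.

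\begin{lemma}\label{lem:align}
Let $\theta_0=H^2R^{-2}$. There are directions $e(C)$ with the following property. If we delete from each plank $W$ the curves with $\angle(e(C),e_W)>\theta_0$, the new value of $\Sigma$ is at least $\Sigma/2-O(LR^2)$.
\end{lemma}

\begin{proof}
Cut each plank into $O(H)$ pieces by the cubes of side $\rho=H^{-1/2}R$. For each plank $W\ni C$, let $\mu_C$ give to $e_W$ the mass $1/H$ times the size of the piece containing $C$.

Fix $J_1$, $J_2$ and $C_1$. We count the pairs $(C,C_2)$ such that $C$ lies in the piece of $C_1$ over $J_1$, and $C_2$ lies in the piece of $C$ over $J_2$. We require that the two normals make an angle $\theta>\theta_0$. The curve $C_2$ determines the second piece. By \eqref{scale}, the intersection of the two pieces is an $(O(H/R),O(H/(R\theta)))$-plank over $J'$.

If $\theta\ge R^{-1/2}$, this intersection has at most one curve, by Lemma~\ref{lem:count}(iii). There are $O(\rho^4)$ choices for $C_2$, by Lemma~\ref{lem:count}(i).

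If $\theta<R^{-1/2}$ lies in a given dyadic range, then $C_2$ lies in an $(O(1+\theta\rho),O(\rho))$-plank determined by $C_1$. By Lemma~\ref{lem:count}(ii), the number of pairs is
\[
\la(1+\theta^2\rho^2)\,\rho^2\,\big(1+H^2(R\theta)^{-2}\big)\ll\rho^4/H .
\]

So the total is $O(\rho^4)$, and \eqref{major} gives directions for which its left side is $O(L\rho^2)$. Let $W^-$ be the deleted part of $W$. By Cauchy's inequality over the pieces, $H^{-1}\sum_J\sum_W|W^-|^2\ll HL\rho^2=LR^2$.
\end{proof}

We perform this deletion. Two curves in a common plank now satisfy
\begin{equation}\label{fat}
|z|\ll H^{1/2}R,\qquad|e(C)^Tz|\ll H^3/R,\qquad\angle(e(C),e(C'))\le2\theta_0 .
\end{equation}

\subsection{Prolonging a plank}
\begin{lemma}\label{lem:grow}
For $i\ge1$ we have $\Pi(\ell)\ll1+\Pi(H\ell)$.
\end{lemma}

\begin{proof}
Call $(C,C')$ an \emph{edge} if $\omega(C,C')>0$, and call $s=|z_1|/(H^{1/2}R)$ its \emph{size}. By \eqref{scale},
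\begin{equation}\label{edge}
s\ll1,\qquad\omega(C,C')\ll1/(Hs),\qquad\det z\ll1 .
\end{equation}
Let $s_0=H^{-1/200}$. For fixed $C$ and $J$, the curves joined to $C$ over $J$ by edges of size at most $s_0$ lie in $O(1/s_0)$ planks over $J$ with parameters $(1,s_0R)$. Their number is $\la s_0R^2$. So these edges have total weight $O(LR^2)$, and we remove them. To each remaining edge we assign the direction $e(C,C')$ orthogonal to $z_1$.

\step{Step 1: coordinates.} Put $\theta_1=H^{-1/2}R^{-2}$. Call a path $C_1,C,C_2$ \emph{twisted} if the directions of its edges make an angle greater than $\theta_1$. We shall show that, for fixed $C_1$, the twisted paths have total weight $O(R^4)$, where the weights of the two edges are multiplied.

Let $e=e(C_1)$. If a curve has difference $z$ from $C_1$, give it the coordinates
\[
u=H^{1/2}R\,e^Tz,\qquad v=H^{-1/2}R^{-1}(e^\perp)^Tz\qquad(u,v\in\R^2).
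\]
Put $n=HR^2$. By \eqref{fat}, the curves within two edges of $C_1$ have $v\ll1$. By Lemma~\ref{lem:count}(ii), $\la n/H^2$ of them have $v$ in a given disc of radius $1/H$.

Along an edge, \eqref{edge} gives $\det(\Delta u,\Delta v)\ll1$. Hence $\Delta u=\mu\,\Delta v+O(1/s_0)$, where $\mu$ is the ratio of the second components of $\Delta u$ and $\Delta v$. The direction of the edge makes an angle with $e$ whose tangent is $\mu/(HR^2)$, up to a fixed sign.

\step{Step 2: reguli.} Let $C$ and $C_2$ have coordinates $(u,v)$ and $(u_2,v_2)$, and let $\mu,\mu'$ belong to the two edges of a twisted path. Then $|\mu-\mu'|\gg H^{1/2}$, and
\[
\det(u_2,v_2)=(\mu-\mu')\det(v,v_2)+O(1/s_0).
\]
Since $|v|\gg s_0$, there are $\la H^{-1/5}n^2$ paths with $|\det(v,v_2)|\le H^{-1/4}$. In the other twisted paths we have $|\det(u_2,v_2)|\gg H^{1/4}$. Call such a curve $C_2$ \emph{skew}, and let $d(C)$ be the number of skew neighbours of $C$.

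To bound $\sum d(C)^2$, we fix skew curves $C_2,C_3$ and count the common neighbours $C$ of $C_1,C_2,C_3$. There are $\la H^{-1/16}n^2$ pairs with $|\det(v_2,v_3)|\le H^{-1/8}$, and for these we use the trivial bound. For any other pair, \eqref{edge} gives
\[
\det(u_j,v_j-v)-\mu\det(v,v_j)\ll1/s_0\qquad(j=2,3).
\]
Eliminating $\mu$, we obtain
\[
Q(v):=\det(u_2,v_2-v)\det(v,v_3)-\det(u_3,v_3-v)\det(v,v_2)\ll1/s_0 .
\]
The linear part of $Q$ takes the value $\det(u_2,v_2)\det(v_2,v_3)$ at $v_2$, so $\|Q\|\gg H^{1/8}$. A quadratic polynomial of norm $1$ is $O(\delta)$ on an area $O(\delta^{1/2})$ of a bounded square. Hence there are $\la H^{-0.06}n$ choices for $C$.

It follows that $\sum d(C)^2\la H^{-0.06}n^3$ and $\sum d(C)\la H^{-0.03}n^2$. Each path has weight $\ll(Hs_0)^{-2}$. So the twisted paths have total weight $\la H^{-0.02}R^4$, as claimed.

\step{Step 3: the new planks.} By \eqref{major} there are directions $e'(C)$ such that, apart from edges of total weight $O(LR^2)$, the direction of each edge is within $\theta_1$ of $e'$ at both ends. By \eqref{edge}, these edges satisfy
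\[
|e'(C)^Tz|\ll|\det z|/|z_1|+\theta_1|z|\ll1/R .
\]
Round the $e'(C)$ to a grid of spacing $\theta_1$. For each rounded direction, divide its curves by a grid of boxes into $(1/R,R)$-planks $W'$ over $J'$ with that normal.

Edges of size about $s\ge s_0$ join a given $W'$ to $O(Hs^2)$ planks. By Cauchy's inequality there are $\ll Hs^2\sum|W'|^2$ such edges, of total weight $\ll s\sum|W'|^2$. Summing over dyadic $s$ gives $\Sigma\ll LR^2+\sum|W'|^2$. Now average over $J'$.
\end{proof}

\subsection{The last length}
\begin{lemma}\label{lem:end}
We have $\Pi(\ell_*)\ll1$.
\end{lemma}

\begin{proof}
Let $\ell=\ell_*$, and suppose that $\Sigma/(LR^2)$ exceeds a large constant for some $J'$.

\step{Step 1: removing stars.} Let $A_1$ be a large absolute constant. We delete from each plank $W$ over $J$ the curves having a point $q$ with $d_q:=|\det(e_W,\hat x_q)|\le Z^{-A_1}$. We claim that $O(R^2)$ curves are deleted from $W$. Then $\Sigma/(LR^2)$ remains large.

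By (R3) there are $\ll Z^{3-A_1}R^2$ such points. If $d_q\ge Z^{-21}/R$, then $q$ belongs to $\la1$ curves of $W$, by \eqref{share} and (R2), with an exponent independent of $A_1$. If $d_q<Z^{-21}/R$, then $\hat x_q^Tz\ll Z^{-21}$ for all differences $z$ of $W$ over $J$. By (R4), there is at most one such point. By \eqref{share} and (R2), it belongs to $O(\ep^{1/2}R^2)$ curves of $W$. This proves the claim.

\step{Step 2: local coordinates.} Let $\rho=H^{3/8}$, and group the curves according to the cube $\mathcal Q$ of side $\rho$ containing $\pi_{J'}(C)$. There are $O(L/\rho^4)$ cubes, since $w_C$ and $\dot w_C$ are bounded. In each occupied cube fix a curve $C_0$. To each point $q$ of a curve in $\mathcal Q$ attach
\[
(x_q,v_q)\in\R^3,\qquad v_q=\rho^{-1}j_{J'}(\phi_q-w_{C_0}\cdot\hat x_q)\ll1 .
\]
For $1/S\le h'\le h\le1$ with $h\ge1/\rho$, condition (R3) shows that
\begin{equation}\label{box}
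\text{a box with sides $h',h,h$ contains $\la1+h'h^2\rho^2$ of these points.}
\end{equation}

\step{Step 3: companions.} Let $h=Z^{A_2}H^{-1/4}$ and $n=h^3\rho^2=Z^{3A_2}$, with a large absolute constant $A_2$. Call $C=(p_1,p_2)$ and $C'=(p_3,p_4)$ \emph{companions} if $\omega(C,C')>0$, both lie in the same $\mathcal Q$, and $p_1,p_3$ lie in the same cube of a grid of side $h$ in the coordinates $(x,v)$.

These conditions cut each plank into $O(R^2/n)$ classes. So the pairs of companions have total weight $\gg\Sigma n/R^2$, which is a large multiple of $Ln$.

Given $C$, the point $p_3$ determines $C'$, by \eqref{share}, \eqref{fat}, Step~1 and Lemma~\ref{lem:count}(iii). By \eqref{box}, $C$ has $\la n$ companions, and $\la n^{1/2}$ of them have $|x_3-x_1|\le hn^{-1/2}$. These exponents do not depend on $A_2$. So the latter pairs, together with the pairs of weight $\omega\le Z^{-A_2}$, have total weight $O(Ln)$. Hence $\ga L$ curves have a companion with
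\[
\omega(C,C')\ga1,\qquad|x_3-x_1|\approx H^{-1/4}.
\]
We fix a cube $\mathcal Q$ that contains $\ga\rho^4$ of these curves.

\step{Step 4: four points on a parabola.} Take such a pair, and let $e=e(C)$. Write $e=c_1\hat x_1+c_2\hat x_2=-c_3\hat x_3-c_4\hat x_4$. By Step~1, $|c_j|\approx1$. We have
\[
\sum c_j\hat x_j=0,\qquad\Phi:=e\cdot(w_C-w_{C'})=\sum c_j\phi_{p_j}.
\]
By \eqref{fat}, $\sum c_jv_j\ll H^3/R$.

Suppose that $C$ and $C'$ lie in a plank $W$ over $J$. Since both lie in $\mathcal Q$, the second column of their difference over $J$ is $O(1)$. As $\angle(e,e_W)\le\theta_0\le1/R$, it follows that $\dot\Phi(t_J)\ll\sigma_\ell/(R\ell)$. This happens at two times at distance $\ga H\ell$. By the mean value theorem and the $C^3$ bound,
\[
|\ddot\Phi(t_{J'})|\la\sigma_\ell/(RH\ell^2)\asymp H^{-1/2}.
\]

Let $\Theta$ and $\dot\Theta$ belong to $C_0$ at the time $t_{J'}$, and consider the functional $Q\mapsto\sum c_jQ(x_j)/\Theta(x_j)$ on polynomials of degree at most $2$. It vanishes on $\Theta^2$ and $\Theta\dot\Theta$. By \eqref{curv}, it is $\la H^{-1/2}$ on $\dot\Theta^2$. By (R1) and \eqref{curv}, these three polynomials form a basis with determinant $\approx1$. So the functional has norm $\la H^{-1/2}$.

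Taking $Q=(x-x_1)(x-x_2)$ gives $|x_4-x_2|\approx H^{-1/4}$. Next put $\tilde v_q=\Theta(x_q)v_q$, and let $Q$ be the $\R^2$-valued quadratic polynomial with $Q(x_j)=\tilde v_j$ for $j=1,2,3$. Then $\|Q\|\la1$, and so $|\tilde v_4-Q(x_4)|\la H^{-1/2}$. In particular, $p_4$ is at distance $\la H^{-1/4}$ from $p_2$ in the coordinates $(x,v)$.

Write $s(q,q')=(\tilde v_q-\tilde v_{q'})/(x_q-x_{q'})$. Since $Q'(x_1)+Q'(x_2)=2s(p_1,p_2)$, we obtain
\begin{equation}\label{slopes}
|2s(p_1,p_2)-s(p_1,p_3)-s(p_2,p_4)|\la H^{-1/4}.
\end{equation}

\step{Step 5: the contradiction.} By \eqref{box}, the cube $\mathcal Q$ has $\la\rho^2$ points, and each has $\la1$ others at distance $\la H^{-1/4}$. For every point $q$ choose one of these at random, and let $\varsigma(q)$ be the corresponding slope. By \eqref{slopes}, for some choice there are $\ga\rho^4$ pairs with
\[
|2s(p_1,p_2)-\varsigma(p_1)-\varsigma(p_2)|\la H^{-1/4}.
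\]
By Cauchy's inequality, there are $\ga\rho^6$ triples $(p_1,p_2,p_2')$ for which this holds with both $p_2$ and $p_2'$. By \eqref{box}, we may require $|x_2-x_2'|\ga1$.

Fix $p_2,p_2'$ that occur with $\ga\rho^2=H^{3/4}$ points $p_1$. For these points, $s(p_1,p_2)-s(p_1,p_2')$ is constant up to an error $\la H^{-1/4}$. Clearing denominators, we see that $\tilde v_1$ agrees, up to such an error, with a fixed quadratic polynomial in $x_1$ of norm $\la1$. By \eqref{box}, only $\la H^{1/4}$ points do so. This is a contradiction when $A$ is large.
\end{proof}

\section{Proof of Theorem~\ref{thm:cover}}\label{sec:cover}
Choose $\nu$ with $S^\nu=\ep^{-1/200}$, and let $k$ be given by Fact~\ref{F:WZ}. Both are absolute constants. Fix an integer $n\ge2200k$. If $\kappa_1$ is small, there are lengths $\ell_1<\dots<\ell_{n+1}$ in $[m^{-4/5},m^{-3/5}]$, all of the form $\ell_*H^{-i}$, with consecutive ratios $S$.

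\step{Step 1: choosing a scale.} Let $I$ be the given set. Call $(C,J)$ \emph{occupied} if $(C,J_0)\in I$ for some $J_0\subset J$. By dyadic pigeonholing, we may pass to a subset of density $\gg\beta(\log m)^{-n-1}$ that is uniform: at each length $\ell_j$, all occupied pairs contain comparable numbers of elements of $I$.

The densities $\beta_j$ of the occupied pairs satisfy $\ep^{11}\le\beta_1\le\dots\le\beta_{n+1}\ll1$. Choose $j$ with $\beta_j/\beta_{j+1}\gg\ep^{11/n}$, and write $\ell=\ell_j$, $\ell'=\ell_{j+1}$. By Lemma~\ref{lem:reg}, we may discard the irregular pairs at length $\ell'$.

\step{Step 2: removing dense planks.} Let $\Delta=A_3/\beta_{j+1}$ with a large constant $A_3$. Over each $J'$ of length $\ell'$, we successively remove $(a,b)$-planks of occupied curves that satisfy
\[
R^{-2}\le a\le b\le2R^2,\qquad\text{number of curves}>\Delta abR^4,
\]
until none remains.

We determine the shape of such a plank. If $a\ge Z^2$, Lemma~\ref{lem:count}(i) bounds its size by $O(a^2b^2)$, which is too small. So $a<Z^2$, and Lemma~\ref{lem:count}(ii) gives $abR^4\la1+b^2$. If $b\le1$, then $b\la R^{-2}$, and the plank has only one curve by Lemma~\ref{lem:count}(iii). This is again too small. Hence $a\la R^{-2}$ and $b\ga R^2$.

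The plank therefore has $n'\gg\Delta b^2$ curves, and it splits into $O(b^2/R^2)$ planks $W$ with parameters $(1/R,R)$. These satisfy $\sum|W|^2\gg\Delta R^2n'$. By Proposition~\ref{prop:planks}, the removed pairs have density $\ll1/\Delta$. For large $A_3$, a positive proportion of $I$ survives.

\step{Step 3: the Kakeya estimate.} Fix $J'$, and fix a cube of side $R^2$ from a grid in the range of $\pi_{J'}$. Take its corner as origin. To a surviving curve in this cube with coordinates $(z_0,z_1)$, attach the tube
\[
\{(t,v):0\le t\le1,\ |v-R^{-2}(z_0+tz_1)|\le1/S\}.
\]
These tubes are essentially distinct, by Lemma~\ref{lem:count}(iii).

If a convex set $\mathcal K$ contains one of them, its projection along that tube has area $O(\operatorname{vol}\mathcal K)$. So the tubes in $\mathcal K$ form an $(a,b)$-plank with $abR^{-4}\ll\operatorname{vol}\mathcal K$. By Step~2 there are $\ll\Delta S^2\operatorname{vol}\mathcal K$ of them. After a fixed rescaling, Fact~\ref{F:WZ} applies with $\delta\asymp1/S$.

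Call an occupied pair $(C,J)$, with $J\subset J'$ and $|J|=\ell$, \emph{heavy} if its cell contains more than $M$ occupied pairs from our cube. Suppose that at least half of the occupied pairs are heavy. From each tube choose the parts lying over its heavy intervals. By uniformity, Fact~\ref{F:WZ} applies with $\theta\gg\ep^{11/n}$.

The parts belonging to one cell lie in a ball of radius $O(1/S)$, since $\ell'^2\le\sigma_\ell$. So the union of the chosen parts has volume $\ll|\mathbb T|S^{-2}/M$. Comparing the two bounds gives
\[
M\ll S^\nu\ep^{-11k/n}\Delta\ll\ep^{-1/100}/\beta_{j+1}.
\]
Take $M$ to be a large constant times the right side, and discard the heavy pairs. A positive proportion of $I$ still survives. Each cell at length $\ell$ receives curves from $O(1)$ cubes, so it now contains $O(M)$ surviving curves.

\step{Step 4: descent to $\ell_0$.} Over each $J$ of length $\ell$, split the surviving curves into $O(M)$ sets that are $1$-separated under $\pi_J$. Put $s=(\ell/\ell_0)^{1/2}$. Suppose that two curves share a cell over $J_0\subset J$, where $|J_0|=\ell_0$. Since $\ell^2\le\sigma_{\ell_0}$, their difference over $J$ satisfies $|z_1|\ll s$ and $|z_0+tz_1|\ll1/s$ for all $t$ corresponding to $J_0$.

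Let $n_{\mathfrak c}$ be the number of surviving elements of $I$ in a cell $\mathfrak c$. Apply Lemma~\ref{lem:lines} to each separated set, and then Cauchy's inequality. For any $\nu'>0$ this gives
\[
\sum_{\mathfrak c}n_{\mathfrak c}^2\ll_{\nu'}m^{\nu'}M\beta_jL/\ell_0\ll m^{\nu'}\ep^{-1/100}L/\ell_0 .
\]
On the other hand, $\sum n_{\mathfrak c}\gg\beta(\log m)^{-n-1}L/\ell_0$. Take $\nu'=\kappa/200$. By Cauchy's inequality, at least $\ep^{1/50}\beta^2L/\ell_0$ cells are occupied.\qed

\section{Open problems}
\begin{enumerate}
\item \emph{An explicit exponent.} Our $\delta_0$ depends on the exponent $k$ in Fact~\ref{F:WZ}. A numerical value would require an explicit version of that result.
\item \emph{The hyperbolic circle problem.} Cutting an arc in two leads there to incidences between points and straight lines in the plane. Pairs of points then give no curves, and our argument does not apply.
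\end{enumerate}

\end{document}
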